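\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\begin{document}
\title[Singular periodic minimal hypersurfaces]{Monotone minimal hypersurfaces in boxes, with applications to singular periodic minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimal hypersurfaces generated by reflections from a monotone piece in a rectangular box. We show that every minimal cone over a product of two spheres is the tangent cone, at an isolated singular point, of a closed embedded minimal hypersurface in a flat torus. In particular, we obtain an $E_8$-periodic minimal hypersurface in $\R^8$ and a Leech-periodic one in $\R^{24}$ whose singularities are all modelled on Simons cones. This answers a question of Tkachev for these cones.
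\end{abstract}
\maketitle

{\bf Keywords:} periodic minimal hypersurfaces; isolated singularities; Simons cone; Allen--Cahn equation

\vspace{1mm}
{\bf MSC(2020):} 53A10, 49Q05, 35J61

\section{Introduction}

Reflecting a single piece in the faces of a box is one of the oldest ways to produce a complete minimal surface, the Schwarz P surface being the standard example. Higher dimensional analogues were given by Choe and Hoppe \cite{CH}. Here we use reflections to produce complete minimal hypersurfaces with prescribed singularities. The models for the singularities are the quadratic minimal cones
\begin{equation}\label{eq-cone}
C_{p,q}=\{(x,y)\in\R^p\times\R^q \mid (q-1)|x|^2=(p-1)|y|^2\},\qquad p,q\geq2 .
\end{equation}
They include the Clifford cone $C_{2,2}$ and the Simons cones $C_{m,m}$, $m\geq 4$, which are area minimizing \cite{BDG}.

Our first motivation is the scarcity of global examples. Caffarelli, Hardt and Simon \cite{CHS} constructed minimal hypersurfaces with one isolated singularity which are not cones, and Smale \cite{Sm1} constructed minimal hypersurfaces with many isolated singularities. All of these have a boundary. The closed examples of \cite{Sm2} and the complete examples of \cite{Si3} are minimal for ambient metrics which are built for the purpose.

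Recently Tkachev \cite{Tk} described, in terms of lemniscatic functions, a $D_4$-periodic minimal hypersurface in $\R^4$ whose singularities are modelled on the Clifford cone. He asked \cite[Question 9.5]{Tk} whether there are analogous periodic minimal hypersurfaces in $\R^8$ and $\R^{24}$, related to the lattice $E_8$ and to the Leech lattice, with singularities modelled on other cones, for instance on the Simons cone. This question is our second motivation.

We prove that {\em every} cone $C_{p,q}$ is the tangent cone at an isolated singular point of a properly embedded minimal hypersurface in $\R^{p+q}$ which is periodic under a lattice of full rank (Theorem \ref{thm-main}). In each even dimension $2m$ we obtain an example with full cubic symmetry. Its singular set is determined explicitly, and all its singularities are modelled on $C_{m,m}$ (Theorem \ref{thm-simons}). For $m=2$ its symmetries and singular points are those of Tkachev's hypersurface, while for $m=4$ and $m=12$ it is periodic under $E_8$ and under the Leech lattice respectively. We know of no earlier complete embedded minimal hypersurface in Euclidean space with more than one isolated singularity modelled on an area minimizing cone.

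In place of explicit formulas we use monotonicity: inside the box, all components of the unit normal have the same sign. This property is familiar from the periodic isoperimetric problem (see e.g.\ \cite{Ros}), and Tkachev's example has it. We show that it confines the singularities to the vertices of the box and forces the tangent cones to be quadratic. It then remains to make the hypersurface pass through a prescribed vertex. For this we treat the ratio of two edge lengths of the box as an additional unknown in a fixed point problem for the Allen--Cahn equation. Minimal hypersurfaces are obtained from the solutions by the theory of Hutchinson, Tonegawa and Wickramasekera \cite{HT,To,TW}, as in Guaraco's min-max construction \cite{Gu}. Our solutions may be viewed as periodic relatives of the saddle solutions of Cabr\'e and Terra \cite{CT}.

The sections are arranged in the following way. Section 2 introduces monotone hypersurfaces and proves their regularity away from the vertices. Section 3 determines the tangent cones. The solutions of the Allen--Cahn equation are constructed in Section 4, and Section 5 derives the periodic minimal hypersurfaces from them. In Section 6 we apply the results on tangent cones to symmetrized isoperimetric regions in rectangular tori.

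\section{Monotone hypersurfaces in boxes}

This section fixes the class of hypersurfaces under consideration and locates their singular points.

\subsection{Basic definitions}

\emph{Throughout, $n\geq4$. A hypersurface is a non-empty closed set $M\subset\R^n$ with the following properties: the set $\reg M$ of points near which $M$ is a smooth embedded hypersurface is dense in $M$ and has locally constant mean curvature, and $\sing M=M\setminus\reg M$ satisfies $\HH^{n-3}(\sing M)=0$. We call $M$ minimal if it is the support of a stationary integral varifold.}

The usual cut-off argument shows that a minimal hypersurface is stationary with multiplicity one, and we give it this multiplicity. For any hypersurface, $\reg M$ is real analytic. The components $\nu_k$ of a unit normal are Jacobi fields, that is, $\Delta\nu_k+|A|^2\nu_k=0$, where $A$ is the second fundamental form.

\begin{lemma}\label{lem-plane}
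If a non-empty open piece of $\reg M$ lies in a hyperplane $\Pi$, then $\Pi\subset M$. Any two hyperplanes contained in $M$ are parallel.
\end{lemma}
\begin{proof}
The set $\Pi\setminus\sing M$ is connected. By analyticity, those of its points near which $M$ coincides with $\Pi$ form an open and closed subset. Two non-parallel hyperplanes in $M$ would produce a singular set of dimension $n-2$.
\end{proof}

A {\em box} is a product $D=I_1\times\dots\times I_n$ of closed, possibly unbounded, intervals with non-empty interiors $I_k^\circ$. The reflections in its faces generate a group $W$ with fundamental domain $D$. The hyperplanes of the reflections in $W$ are called {\em mirrors}, and we put
\[S_k=\{X\in\R^n\mid X_k\in I_k^\circ\}.\]
A vertex of $D$ has {\em type} $(p,q)$ if $p$ of its coordinates are lower endpoints and $q=n-p$ are upper endpoints. We write $X\leq Y$ if $X_k\leq Y_k$ for all $k$, and $X\ll Y$ if $X_k<Y_k$ for all $k$. Finally, $\one$ denotes a vector with all entries equal to $1$.

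\begin{definition}\label{def-mon}
A hypersurface $M$ is called {\bf monotone} with respect to $D$ if
\begin{enumerate}
\item[(a)] $M$ is invariant under $W$;
\item[(b)] no two points of $M\cap D^\circ$ satisfy $X\ll Y$;
\item[(c)] $M$ contains no mirror.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-basic}
Let $M$ be monotone with respect to $D$.
\begin{enumerate}
\item The set $\reg M\cap D^\circ$ is connected and dense in $M\cap D$.
\item There are closed sets $E^\pm$ with non-empty interiors such that $E^+\cup E^-=D$ and $E^+\cap E^-=M\cap D$, and such that for $X\leq Y$ in $D$
\[X\in E^+\Rightarrow Y\in E^+,\qquad Y\in E^-\Rightarrow X\in E^-.\]
In particular, if $X\leq Z\leq Y$ and $X,Y\in M\cap D$, then $Z\in M$.
\item $\reg M$ meets the mirrors orthogonally. It has a $W$-equivariant unit normal $\nu$ with $\nu_k\geq0$ in $S_k$ for all $k$.
\item For each $k$, either $\nu_k>0$ on $\reg M\cap S_k$, or $\nu_k\equiv 0$ and $M$ is invariant under all translations in the direction $e_k$.
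\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2). By (c) and Lemma \ref{lem-plane}, the mirrors meet $M$ in a nowhere dense set. Hence $N=M\cap D^\circ$ is dense in $M\cap D$. Put $G=N+(0,\infty)^n$ and $\Gamma=\partial G$. By (b) we have $N\subset\Gamma$. If $X\in\overline G$ and $X\ll Y$, then $Y\in G$. Therefore $\Gamma$ is a Lipschitz graph over $\one^\perp$.

We claim that $\Gamma\cap D^\circ$ is connected. Given two of its points $X,Y$, choose $P,P'\in D^\circ$ with $P\ll X,Y\ll P'$. For each $Z$ on the segment $XY$, the broken line $PZP'$ meets $\Gamma$ in exactly one point. This point depends continuously on $Z$, which proves the claim.

Since $\sing M$ is closed and $\HH^{n-2}$-null, the set $(\Gamma\cap D^\circ)\setminus\sing M$ is connected as well. Its subset $\reg M\cap D^\circ$ is non-empty and closed, and it is open by invariance of domain. So the two sets coincide. This gives (1) and $N=\Gamma\cap D^\circ$.

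Let $E^+$ and $E^-$ be the closures of $G\cap D^\circ$ and $D^\circ\setminus\overline G$. A ball meeting both of these open sets meets $N$, so $E^+\cap E^-=\overline N$. Let $X\leq Y$ in $D$, and suppose that $X^i\to X$ with $X^i\in G\cap D^\circ$ and $Y^i\to Y$ with $Y^i\in D^\circ$. The coordinatewise maxima of $X^i$ and $Y^i$ lie in $G\cap D^\circ$ and tend to $Y$. This proves the statement on $E^+$. For $E^-$ one uses minima.

(3). In $D^\circ$ take the normal pointing into $G$. Its components are non-negative. Let $X\in\partial D$ be a regular point. The tangent hyperplane at $X$ is invariant under the reflection in each mirror through $X$. It cannot equal such a mirror, for then $M$ would locally be a reflection invariant graph over the mirror, and so would coincide with it. Hence it is orthogonal to these mirrors. Writing $M$ near $X$ as a graph over its tangent hyperplane, we see that the part in $D^\circ$ is connected, and that a local unit normal is equivariant under the stabilizer of $X$. So $\nu$ extends as stated.

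(4). Suppose that $\nu_k$ vanishes at a regular point of $S_k$. By the strong maximum principle it vanishes nearby. By analyticity and (1) it vanishes identically. Then a line in the direction $e_k$ which meets $\reg M$ and misses $\sing M$ lies in $M$. The union of the lines in this direction through $\sing M$ is $\HH^{n-1}$-null, so the claim follows by taking closures.
\end{proof}

We call the coordinate $X_k$ {\em active} if the first alternative in (4) holds.

\subsection{Regularity away from the vertices}

The following three results from the theory of minimal hypersurfaces will be used.

\begin{theorem}\label{thm-known}\
\begin{enumerate}
\item {\rm (\cite[Theorem A]{Il}; see also \cite[Section 19]{Wi})} Let $M_1,M_2$ be the supports of stationary integral $(n-1)$-varifolds in an open subset of $\R^n$. If $\HH^{n-3}(M_1\cap M_2)=0$, then $M_1\cap M_2=\emptyset$.
\item {\rm (\cite{Si1})} Let $O\subset\R^{n-1}$ be open and let $K\subset O$ be relatively closed with $\HH^{n-2}(K)=0$. Every smooth solution of the minimal surface equation on $O\setminus K$ extends smoothly to $O$.
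\item {\rm (\cite{SS})} Let smooth, properly embedded, two-sided stable minimal hypersurfaces in an open subset of $\R^n$ converge as varifolds. Then the singular set of the support of the limit has dimension at most $n-8$, and is empty if $n\leq7$. Near regular points the convergence is smooth, with finite multiplicity.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop-reg}
Let $M$ be a monotone minimal hypersurface and let $X_k$ be active. Then $M\cap D$ contains no segment in the direction $e_k$, and $M$ has no singular point in $S_k$.
\end{proposition}

\begin{proof}
Fix $t>0$ and put $O=S_k\cap(S_k-te_k)$. Suppose that $X\in O$ and that $X$ and $X+te_k$ lie in $M$. By Lemma \ref{lem-basic} (2) and the reflection symmetry, the segment between them lies in $M$. Since $\nu_k>0$ on $\reg M\cap S_k$, the point $X$ is singular. Thus $M\cap(M-te_k)\cap O\subset\sing M$, and this intersection is empty by Theorem \ref{thm-known} (1). So each line in the direction $e_k$ meets $M\cap S_k$ at most once. This gives the first statement.

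Now let $P\in M\cap D\cap S_k$. For small $\delta>0$ we have $P\pm\delta e_k\in D\setminus E^\mp$. The same holds with $P$ replaced by any nearby $Z\in D$ with $Z_k=P_k$. Hence the segment from $Z-\delta e_k$ to $Z+\delta e_k$ meets $M$, and it does so exactly once. After reflecting, we see that $M$ is near $P$ the graph of a continuous function over $e_k^\perp$. Since $\nu_k>0$, this function is smooth outside the projection of $\sing M$. By Theorem \ref{thm-known} (2) it is smooth everywhere.
\end{proof}

Together with Lemma \ref{lem-basic} (2) this yields

\begin{corollary}\label{cor-anti}
Let $M$ be a monotone minimal hypersurface for which all coordinates are active. Then each point of $\sing M\cap D$ is a vertex of $D$, and no two distinct points of $M\cap D$ satisfy $X\leq Y$.
\end{corollary}

\section{Tangent cones of monotone minimal hypersurfaces}

Here we show that the tangent cone at a vertex depends only on the type of the vertex.

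\subsection{Monotone minimal cones}

\begin{proposition}\label{prop-cone}
Assume that each $I_k$ is one of $\R$, $[0,\infty)$, $(-\infty,0]$. Let $C$ be a minimal hypersurface which is a cone with vertex $0$ and is monotone with respect to $D$. Then one of the following holds.
\begin{enumerate}
\item Some active coordinate has $I_k=\R$, and $C$ is a hyperplane.
\item $C=C_{p,q}\times\R^l$ with $p,q\geq2$. Here $x$ consists of the active coordinates with $I_k=[0,\infty)$, $y$ consists of those with $I_k=(-\infty,0]$, and the $l$ remaining coordinates are inactive.
\end{enumerate}
\end{proposition}

\begin{proof}
If an active coordinate has $I_k=\R$, then $C$ is smooth at $0$ by Proposition \ref{prop-reg}, and (1) holds. Otherwise write $C=C'\times\R^l$, where $C'\subset\R^{d+2}$ lies in the space of the active coordinates. By Proposition \ref{prop-reg}, $C'$ is smooth away from $0$. If there were only one active coordinate, $C$ would be a mirror. If there were two, $C'$ would consist of four rays and $\sing C$ would have dimension $n-2$. So $d\geq1$, and the link $\Sigma$ of $C'$ is a closed minimal hypersurface of $S^{d+1}$. On $\Sigma$ we have
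\[\Delta X_k=-d\,X_k,\qquad \Delta\nu_k=-|A|^2\nu_k .\]

The function $\nu_k$ vanishes on the mirror $X_k=0$, which $\Sigma$ meets orthogonally. Hence $\phi_k=\nu_k/X_k$ is smooth on $\Sigma$. By Lemma \ref{lem-basic} and Hopf's boundary lemma, $\phi_k$ is positive everywhere if $I_k=[0,\infty)$, and negative everywhere if $I_k=(-\infty,0]$. It satisfies
\[\operatorname{div}(X_k^2\nabla\phi_k)=(d-|A|^2)X_k^2\phi_k .\]
Multiplying by $\phi_k^{-1}-\phi_k$ and integrating, we obtain
\begin{equation}\label{eq-picone}
\int_\Sigma X_k^2(1+\phi_k^{-2})|\nabla\phi_k|^2=\int_\Sigma(d-|A|^2)(X_k^2-\nu_k^2).
\end{equation}
The right sides add up to zero, since $|X|=|\nu|=1$. So each $\phi_k$ is locally constant. It is invariant under the reflections, hence constant by Lemma \ref{lem-basic} (1).

Thus $\nu=\Phi X$ on $\Sigma$ for a constant diagonal matrix $\Phi$. Since $\dd\nu=\Phi$ preserves $T_X\Sigma$, the matrix $\Phi$ also preserves the plane spanned by $X$ and $\Phi X$. Taking a point $X\in\Sigma$ with no zero coordinate, we see that $\Phi$ has exactly two distinct eigenvalues. They have opposite signs, because $\langle X,\Phi X\rangle=0$. The same equation shows that $\Sigma$ is open and closed in a product $S^{p-1}(r_1)\times S^{q-1}(r_2)$. By reflection symmetry it is the whole product. Minimality means $(q-1)r_1^2=(p-1)r_2^2$. As $p+q\geq3$, this forces $p,q\geq2$.
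\end{proof}

\begin{remark}
Formula \eqref{eq-picone} combines two instances of Picone's identity. Characterizations of products of spheres by linear relations between $\nu$ and $X$ are well known, see e.g.\ \cite{ABP}.
\end{remark}

\subsection{Positive Jacobi fields near cylindrical cones}

To exclude the factor $\R^l$ we use the growth of positive Jacobi fields at a singular point. This idea goes back to Simon \cite{Si2}. We need a version for fields defined on one half of the cone only.

\begin{lemma}\label{lem-jacobi}
Let $C=C_{p,q}\times\R^l$ with $l\geq1$, let $z$ be a coordinate on $\R^l$, and put $C_+=\reg C\cap\{z>0\}$. Let $N$ be a smooth $(n-1)$-dimensional submanifold. Assume that $r^{-1}N$ converges to $C_+$ as $r\to0$, smoothly and with multiplicity one near each compact subset of $C_+$. Then $\Delta w+|A|^2w=0$ has no bounded positive solution on $N$.
\end{lemma}

\begin{proof}
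Put $\Sigma_+=C_+\cap S^{n-1}$, $d=p+q-2$ and $\rho=|(x,y)|$. On $\Sigma_+$ we have $|A|^2=d/\rho^2$ and $\Delta z=-(n-2)z$. With respect to the measure $z^2\,\dd\mathrm{vol}$, the function $\rho^2$ has the beta distribution with parameters $(d+1)/2$ and $(l+2)/2$. So the mean of $\rho^{-2}$ is $(n-1)/(d-1)$, and
\[\int_{\Sigma_+}\left(|\nabla z|^2-|A|^2z^2\right)=\Big(n-2-\frac{d(n-1)}{d-1}\Big)\int_{\Sigma_+}z^2<0 .\]
The set $\rho=0$ has codimension $d+1\geq3$ in the link. This justifies the integration by parts, and allows us to cut $z$ off to a compactly supported function on $\Sigma_+$ while keeping the strict inequality. Hence there is a smooth domain $\Omega\Subset\Sigma_+$ on which $-\Delta-|A|^2$ has first Dirichlet eigenvalue $\lambda<0$. Let $\varphi>0$ be the eigenfunction.

First let $w$ be a positive Jacobi field on $C_+$, and put $\mu(t)=\int_\Omega w(e^t\theta)\varphi(\theta)\,\dd\theta$. The outward normal derivative of $\varphi$ is non-positive, so Green's formula gives $\mu''+(n-3)\mu'\leq\lambda\mu$. Then $\eta=\mu'/\mu$ satisfies
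\[\eta'\leq\lambda-(n-3)\eta-\eta^2\quad\hbox{on }\R .\]
Put $\gamma=-\lambda/(2n-6)>0$. Wherever $\eta>-\gamma$ we have $\eta'\leq\lambda/2-\eta^2$. If this happened at one point, $\eta$ would blow up in finite backward time. Therefore $\eta\leq-\gamma$, and
\begin{equation}\label{eq-growth}
\mu(-1)\geq e^\gamma\mu(0).
\end{equation}

Now let $w$ be a positive solution on $N$. Near $0$, a part of $N$ is a normal graph over the cone on $\overline\Omega$. So we can define $\mu_N(t)$ in the same way for very negative $t$. Let $t_i\to-\infty$. Since $C_+$ is connected, Harnack's inequality shows that a subsequence of $w(e^{t_i}\,\cdot\,)/\mu_N(t_i)$ converges to a positive Jacobi field on $C_+$. By \eqref{eq-growth},
\[\liminf_{t\to-\infty}\mu_N(t-1)/\mu_N(t)\geq e^\gamma .\]
Hence $\mu_N$ is unbounded, and so is $w$.
\end{proof}

\subsection{The tangent cone at a vertex}

\begin{theorem}\label{thm-sing}
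Let $M$ be a monotone minimal hypersurface for which all coordinates are active. Then $\sing M\cap D$ is the set of vertices of $D$ lying on $M$. If such a vertex has type $(p,q)$, then $p,q\geq2$, and $C_{p,q}$ with multiplicity one is the unique tangent cone there. The rescalings of $M$ converge to it smoothly away from the origin.
\end{theorem}

\begin{proof}
By Corollary \ref{cor-anti} it suffices to consider a vertex on $M$. We take it to be $0$.

Suppose that $p\leq1$ or $q\leq1$. Then there is a mirror $\Pi$ through $0$ such that all points of $\Pi\cap D$ are $\geq0$, or all are $\leq 0$. By Corollary \ref{cor-anti}, $0$ is an isolated point of $M\cap\Pi$. Since $n\geq4$, this contradicts Theorem \ref{thm-known} (1). So $p,q\geq2$.

Let $V$ be a varifold limit of $r_i^{-1}M$, $r_i\to0$, and let $C$ be its support. Near $0$, the part of $M$ in each half space $\{\pm X_k>0\}$ is smooth. It is stable, since $|\nu_k|$ is a positive Jacobi field on it. These half spaces cover $\R^n\setminus\{0\}$. By Theorem \ref{thm-known} (3), $C$ is a minimal hypersurface, and the convergence is smooth near $\reg C\setminus\{0\}$. Conditions (a) and (b) of Definition \ref{def-mon} pass to $C$ and the tangent box of $D$ at $0$.

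Suppose that $C$ contains a mirror $\Pi$. The multiplicity of $V$ on $\Pi\setminus\sing C$ is a constant $j$. The stationary integral varifold $V-j|\Pi|$ is a cone whose support meets $\Pi$ only in $\sing C$. By Theorem \ref{thm-known} (1) its support does not contain $0$, so it vanishes and $C=\Pi$. However, since $p,q\geq2$, the connected set $\Pi\cap D\cap\partial B_{r_i}$ contains a point $\geq0$ and a point $\leq0$. It therefore meets both $E^+$ and $E^-$, and so it meets $M$. At such a point $M$ is orthogonal to $\Pi$, which contradicts the smooth convergence. Hence $C$ is monotone.

The multiplicity of $V$ is one. Indeed, $\one$ is transversal to $\reg C$ in the open tangent box, so two sheets of $r_i^{-1}M$ near a point of this set would violate (b). By Proposition \ref{prop-cone}, there are now only finitely many possibilities for $V$. The set of tangent cones at a point is connected, so $V$ is unique. If some $X_k$ were inactive for $C$, the bounded positive Jacobi field $|\nu_k|$ would contradict Lemma \ref{lem-jacobi}. Thus all coordinates are active for $C$, and $C=C_{p,q}$.
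\end{proof}

\section{Monotone solutions of the Allen--Cahn equation}

By Theorem \ref{thm-sing}, our task is to make a monotone minimal hypersurface pass through a vertex of given type. In this section we solve the corresponding problem for the Allen--Cahn equation.

\subsection{A cone of monotone functions}

\emph{In this section and the next we fix $p,q\geq2$, put $n=p+q$, and write $X=(x,y)\in\R^p\times\R^q$.}

Let $Q=[0,1]^p\times[-1,0]^q$. The origin is a vertex of type $(p,q)$, and $c=(\one,0)$ is the largest point of $Q$. Let $\mathcal C$ be the convex cone of continuous functions $u:\R^n\to\R$ such that
\begin{enumerate}
\item $u$ is even and $2$-periodic in each variable, and $u(X+\one)=-u(X)$;
\item $u$ is invariant under permutations of the $x_i$ and under permutations of the $y_j$;
\item on $Q$, $u$ is non-decreasing in each variable.
\end{enumerate}
For $u\in\mathcal C$ we have $\|u\|_\infty=u(c)$. If also $u(0)=0$, then $u(x,0)\geq0\geq u(x,-\one)$ for all $x$. Hence
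\begin{equation}\label{eq-slice}
u\in\mathcal C,\ u(0)=0\quad\Longrightarrow\quad u(x,\cdot)\hbox{ has a zero in }[-1,0]^q\hbox{ for every }x .
\end{equation}

The functions
\[g=-\frac1p\sum_{i=1}^p\cos\pi x_i,\qquad h=\frac1q\sum_{j=1}^q\cos\pi y_j\]
belong to $\mathcal C$, with $g(0)=-1$ and $h(0)=g(c)=h(c)=1$. By Chebyshev's integral inequality in each variable, every $u\in\mathcal C$ satisfies
\begin{equation}\label{eq-cheb}
\int_Qug\geq0,\qquad\int_Quh\geq0 .
\end{equation}
If both integrals vanish, then $u$ is constant, hence zero.

The next lemma will be used twice to rule out very long boxes.

\begin{lemma}\label{lem-pigeon}
Let $u_i\in\mathcal C$ be uniformly bounded and let $a_i\to\infty$. There are $t_i$ with $t_i\to\infty$ and $a_i-t_i\to\infty$ such that $v_i(\xi,y)=u_i((t_i\one+\xi)/a_i,y)$ satisfies, for every $R$,
\[\int_{[-1,0]^q}\ \sup_{|\xi|,|\xi'|\leq R}|v_i(\xi,y)-v_i(\xi',y)|\,\dd y\longrightarrow0 .\]
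\end{lemma}
\begin{proof}
Divide $[0,a_i]$ into $\lfloor\sqrt{a_i}\rfloor$ equal intervals. On one of them the bounded monotone function $t\mapsto\int_{[-1,0]^q} u_i(t\one/a_i,y)\,\dd y$ increases by $O(a_i^{-1/2})$. Take its midpoint as $t_i$, and use the monotonicity of $u_i$.
\end{proof}

\subsection{Solutions vanishing at a prescribed vertex}

For $0<\alpha<1$ put $\Delta_\alpha=\alpha\Delta_x+(1-\alpha)\Delta_y$. The parameter $\alpha$ encodes the shape of the box.

\begin{theorem}\label{thm-AC}
Let $0<\eps<1/(2\pi)$.
\begin{enumerate}
\item There exist $\alpha\in(0,1)$ and a smooth $u\in\mathcal C$ with $|u|\leq1$ such that
\begin{equation}\label{eq-AC}
-\eps^2\Delta_\alpha u=u-u^3,\qquad u(0)=0,
\end{equation}
and $\partial_ku>0$ in the slab $S_k$ of $Q$ for every $k$.
\item If $p=q$, one can take $\alpha=1/2$ and $u$ invariant under all isometries of the cube $Q$ which fix $c$.
\end{enumerate}
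\end{theorem}

\begin{proof}
{\bf Step 1: The fixed point problem.} Let $F(s)=3s-s^3$ for $|s|\leq1$ and $F(s)=\pm2$ for $\pm s\geq1$. This function is odd, non-decreasing and of class $C^{1,1}$. For $u\in\mathcal C$ let $w=T_\alpha u$ be the periodic solution of
\[(2-\eps^2\Delta_\alpha)w=F(u).\]
Then $|w|\leq1$, and $w\in\mathcal C$. Indeed, the resolvent is a positive average of products of one-dimensional heat operators, and each of these preserves the symmetry under reflections and the monotonicity on $Q$. The remaining symmetries follow from uniqueness. Writing $s^\pm=\max(\pm s,0)$, we set
\[\hat w=w+w(0)^+g+w(0)^-h,\qquad \tilde w=\hat w+\tfrac12\left(\tfrac12-\hat w(c)\right)^+(g+h).\]
Then $\tilde w(c)=\max(\hat w(c),\frac12)$, and $\tilde w$ lies in the closed convex set
\[\mathcal K=\{u\in\mathcal C\mid u(0)=0,\ u(c)\geq\tfrac12\}.\]

Fix $0<\delta<1/2$, and let $\tilde\alpha$ be the point of $[\delta,1-\delta]$ nearest to $\alpha-w(0)$. The map $(u,\alpha)\mapsto(\tilde w,\tilde\alpha)$ of $\mathcal K\times[\delta,1-\delta]$ into itself is continuous for the uniform norm. Its image is precompact by elliptic estimates. By Schauder's theorem it has a fixed point $(u,\alpha)$.

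\vspace{2mm}
{\bf Step 2: We have $u(c)>1/2$.} Otherwise $|u|\leq1/2$. On this range $F'\geq9/4$, so $F(u)-\frac94u\in\mathcal C$. Also $u-w\in\mathcal C$. From \eqref{eq-cheb} we get
\[\int_Qug\geq\int_Qwg=\frac{1}{2+\eps^2\pi^2\alpha}\int_QF(u)g\geq\frac{9/4}{2+\eps^2\pi^2}\int_Qug .\]
The last factor exceeds $1$, so $\int_Qug=0$. In the same way $\int_Quh=0$. Then $u=0$, a contradiction.

Hence $u=\hat w$, and there are three possibilities:
\begin{itemize}
\item $w(0)=0$ and $u=w$;
\item $w(0)>0$, $\alpha=\delta$ and $u=w+w(0)g$;
\item $w(0)<0$, $\alpha=1-\delta$ and $u=w-w(0)h$.
\end{itemize}

\vspace{2mm}
{\bf Step 3: For small $\delta$ only the first possibility occurs.} Interchanging $x$ and $y$ and replacing $u$ by $-u$ exchanges the last two possibilities. So suppose that the second one occurs for a sequence $\delta_i\to0$, with $u_i=w_i+\mu_ig$ and $0<\mu_i\leq1$.

Apply Lemma \ref{lem-pigeon} with $a_i=\delta_i^{-1/2}$, and use the variables $(\xi,y)$. In these variables $\Delta_{\delta_i}=\Delta_\xi+(1-\delta_i)\Delta_y$, and the gradient of $\mu_ig$ tends to zero. By elliptic estimates, a subsequence of $u_i$ converges in $C^1_{loc}$ to a function $v$. This function is independent of $\xi$ and periodic in $y$. It has a zero by \eqref{eq-slice}, and for some constant $\kappa$
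\begin{equation}\label{eq-limit}
(2-\eps^2\Delta)(v-\kappa)=F(v).
\end{equation}

In the slab $0<x_1<1$ the function $\psi_i=\partial_{x_1}w_i$ is non-negative and satisfies
\[(2-\eps^2\Delta_{\delta_i})\psi_i=F'(u_i)(\psi_i+\mu_i\partial_{x_1}g)\geq F'(u_i)\psi_i .\]
The middle term is positive near the zeros of $u_i$, which exist in this slab by \eqref{eq-slice}. So $\psi_i>0$ by the strong maximum principle. Having a positive supersolution, the operator $-\eps^2\Delta_{\delta_i}+2-F'(u_i)$ is non-negative on functions with compact support in the slab. In the variables $(\xi,y)$ these slabs exhaust $\R^n$. Hence
\[\mathcal L=-\eps^2\Delta+2-F'(v)\]
is non-negative on $\R^n$. Cutting off periodic functions at a large scale, we see that $\mathcal L$ is also non-negative on the torus $\R^q/2\Z^q$.

Every element of the kernel of $\mathcal L$ on this torus is therefore a multiple of a positive function. By \eqref{eq-limit} the derivatives $\partial_{y_j}v$ lie in the kernel. They have mean zero, so they vanish. Thus $v$ is constant, and $v=0$. But then $\mathcal L=-\eps^2\Delta-1$, which is negative on constants. This is a contradiction.

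\vspace{2mm}
{\bf Step 4: Conclusion.} For small $\delta$ we now have $u=w$. So $|u|\leq1$, \eqref{eq-AC} holds, and $u$ is smooth. The function $\partial_ku$ solves the linearized equation and is non-negative in $S_k$. Hence it is positive there or vanishes identically. In the latter case $u$ would be independent of $x$ or of $y$, by the permutation symmetry. This would give $u(c)=u(0)=0$ or $-u(c)=u(0,-\one)=u(0)=0$, which is impossible. This proves (1).

For (2), let $\mathcal C'\subset\mathcal C$ consist of the functions invariant under the isometries of $Q$ which fix $c$. These isometries are the permutations of $x_1,\dots,x_p,y_1+1,\dots,y_p+1$. One of them maps $0$ to the opposite vertex $(\one,-\one)$, where $u$ takes the value $-u(0)$. So every element of $\mathcal C'$ vanishes at $0$. Moreover $g+h\in\mathcal C'$, and $T_{1/2}$ preserves $\mathcal C'$. Hence the map of Step 1 has a fixed point in $(\mathcal K\cap\mathcal C')\times\{1/2\}$, and for it the first possibility of Step 2 holds.
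\end{proof}

\section{Periodic minimal hypersurfaces with quadratic singularities}

We now let $\eps\to0$ and obtain our main results.

\subsection{Passing to the limit}

Let $(u,\alpha)$ be as in Theorem \ref{thm-AC}. Put $a=\alpha^{-1/2}>1$, $b=(1-\alpha)^{-1/2}>1$ and $U(x,y)=u(x/a,y/b)$. Then
\begin{equation}\label{eq-U}
-\eps^2\Delta U=U-U^3,\qquad |U|\leq1,
\end{equation}
and $U$ is increasing in each variable on the box $[0,a]^p\times[-b,0]^q$. Between two consecutive mirrors orthogonal to $e_k$, the derivative $\partial_kU$ has no zero. So $U$ is stable there, that is,
\begin{equation}\label{eq-stab}
\int(1-3U^2)\varphi^2\leq\eps^2\int|\nabla\varphi|^2
\end{equation}
for all compactly supported Lipschitz functions $\varphi$ which vanish on the mirrors orthogonal to $e_k$.

\begin{lemma}\label{lem-energy}
There are constants $K$ and $R$, depending only on $n$, such that for every $X\in\R^n$:
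\begin{enumerate}
\item $\int_{B_1(X)}\left(\eps|\nabla U|^2+\eps^{-1}(1-U^2)^2\right)\leq K$;
\item if $|U(X)|\leq1/2$, then $U$ has a zero in $\overline B_{R\eps}(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). We allow $K$ to change from line to line. Interior estimates give $\eps|\nabla U|\leq K$. On each coordinate line, $U$ is monotone between consecutive mirrors, and these are more than $1$ apart. So $\int_{B_2(X)}|\nabla U|\leq K$, and therefore $\int_{B_2(X)}\eps|\nabla U|^2\leq K$.

Let $\zeta$ be a cut-off function for $B_1(X)$ in $B_2(X)$. Multiplying \eqref{eq-U} by $U\zeta^2$ gives $\int U^2(1-U^2)\zeta^2\leq K\eps$. Let $\chi=\min(1,\sigma/\eps)$, where $\sigma$ is the distance to the mirrors orthogonal to $e_1$. Inserting $\varphi=(1-U^2)\zeta\chi$ into \eqref{eq-stab}, we get
\[\int(1-U^2)^2\zeta^2\chi^2\leq3\int U^2(1-U^2)\zeta^2+K\eps\leq K\eps .\]
The set where $\chi<1$ has measure at most $K\eps$ in $B_2(X)$, and (1) follows.

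(2). Choose $R$ such that the first Dirichlet eigenvalue of $B_R$ is less than $3/4$. Suppose that $U>0$ on $\overline B_{R\eps}(X)$. Let $\varphi$ be the first eigenfunction of this ball with $\max\varphi=\varphi(X)=1$, and let $t$ be the largest number with $t\varphi\leq U$. At a point of contact,
\[U(1-U^2)=-\eps^2\Delta U\leq-\eps^2t\Delta\varphi<\tfrac34U .\]
So $U>1/2$ there, and $U(X)\geq t>1/2$. The case $U<0$ is the same.
\end{proof}

We recall the convergence theory for \eqref{eq-U}.

\begin{theorem}\label{thm-HT}
Let $U_i$ be solutions of \eqref{eq-U} on $\R^n$ with $\eps_i\to0$ which satisfy Lemma \ref{lem-energy} (1).
\begin{enumerate}
\item {\rm (\cite[Theorem 1]{HT})} Along a subsequence, the normalized energy measures converge to the weight $\|V\|$ of a stationary integral $(n-1)$-varifold. For each $s\in(0,1)$ the sets $\{|U_i|\leq s\}$ converge to the support of $\|V\|$, locally in the Hausdorff sense.
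\item {\rm (\cite{To,TW})} Let the $U_i$ be stable in a bounded open set $O$. Then the singular set of this support in $O$ has dimension at most $n-8$, and is empty if $n\leq 7$. Moreover, for all $\varphi\in C_c^1(O)$,
\begin{equation}\label{eq-stabV}
\int|A|^2\varphi^2\,\dd\|V\|\leq\int|\nabla\varphi|^2\,\dd\|V\| .
\end{equation}
\end{enumerate}
\end{theorem}

Take $\eps_i\to0$, and let $U_i$, $a_i$, $b_i$ be the corresponding data.

\begin{lemma}\label{lem-limit}
Translate $U_i$ and its box by a vector of the form $(-t_i\one,0)$, and assume that the translated boxes converge to a box $D$. Then, along a subsequence, the zero sets converge to a minimal hypersurface $M$. It is monotone with respect to $D$ and invariant under the permutations of the $x$-coordinates and of the $y$-coordinates.
\end{lemma}

\begin{proof}
Let $M$ be the support given by Theorem \ref{thm-HT}. By Lemma \ref{lem-energy} (2) it is the limit of the zero sets. It is non-empty, because $\min(a_i,b_i)\leq\sqrt2$ and we have \eqref{eq-slice} and its analogue with $x$ and $y$ interchanged. The symmetries pass to the limit.

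Each point outside the $W$-orbits of the vertices of $D$ has a neighbourhood in which $U_i$ is stable for large $i$. Hence $\HH^{n-3}(\sing M)=0$. Condition (b) holds since the $U_i$ are strictly increasing in their boxes. If $M$ contained a mirror, then by the permutation symmetry it would contain a second one orthogonal to the first, as $p,q\geq2$. This is excluded by Lemma \ref{lem-plane}.
\end{proof}

\begin{proposition}\label{prop-bounded}
The sequences $a_i$ and $b_i$ are bounded.
\end{proposition}

\begin{proof}
By symmetry it suffices to exclude $a_i\to\infty$ along a subsequence. In this case $b_i\to1$. Choose $t_i$ by Lemma \ref{lem-pigeon}. Then Lemma \ref{lem-limit} gives a monotone minimal hypersurface $M$ for the box $D=\R^p\times[-1,0]^q$.

We claim that the $x$-coordinates are inactive. Otherwise $\nu_1>0$ at some $X\in\reg M\cap D^\circ$. Fix a small $\tau>0$. Each point $Z$ near $X+\tau e_1$ lies outside $M$ and satisfies $Y\ll Z$ for some $Y\in M\cap D^\circ$. Since $Y$ is a limit of zeros, $U_i(Z)\to1$. Likewise $U_i\to-1$ near $X-\tau e_1$. This contradicts Lemma \ref{lem-pigeon}.

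So $M=\R^p\times M'$ is periodic under a lattice of rank $n$. The slabs between the mirrors orthogonal to $e_1$ exhaust $\R^n$, so \eqref{eq-stabV} holds for all $\varphi\in C^1_c(\R^n)$. Take $\varphi=\zeta(X/r)$ with a fixed cut-off function $\zeta$, and let $r\to\infty$. The right side is $O(r^{n-2})$ by Lemma \ref{lem-energy} (1). If $A\not\equiv0$, the left side grows at least like $r^n$ by periodicity. Hence $A\equiv0$.

By Lemma \ref{lem-plane}, $M$ contains hyperplanes, and they are all parallel. Their normal line lies in $\R^q$ and is invariant under the sign changes and permutations of the $y$-coordinates. For $q\geq2$ there is no such line.
\end{proof}

\subsection{Minimal hypersurfaces with a prescribed quadratic singularity}

\begin{theorem}\label{thm-main}
For all $p,q\geq2$ there exist $a,b>0$ and a connected minimal hypersurface $M\subset\R^{p+q}$ with the following properties.
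\begin{enumerate}
\item $M$ is periodic under the lattice $\Lambda=(2a\Z)^p\times(2b\Z)^q$.
\item $M$ is smooth and embedded outside a subset of $\frac12\Lambda$. At each singular point it has a unique tangent cone, which is quadratic and has multiplicity one.
\item Every point of $\Lambda$ is a singular point of $M$ with tangent cone $C_{p,q}$.
\end{enumerate}
In particular, $M/\Lambda$ is a closed embedded minimal hypersurface with finitely many singular points in a flat torus, and one of these points is modelled on $C_{p,q}$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-bounded} we may assume $a_i\to a$ and $b_i\to b$. Lemma \ref{lem-limit}, with $t_i=0$, gives a monotone minimal hypersurface $M$ for $D=[0,a]^p\times[-b,0]^q$. Since $\Lambda\subset W$, we have (1). Each $U_i$ vanishes at the origin and at the opposite vertex of its box, so $M$ contains $0$ and $(a\one,-b\one)$. The connected set $M\cap D$ therefore meets every face of $D$, and $M$ is connected.

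Suppose that one $x$-coordinate is inactive. Then all of them are, and $M$ contains the largest point $(a\one,0)$ of $D$. By Lemma \ref{lem-basic} (2) this gives $E^-=D$ and $E^+\subset M$. This is impossible, since $E^+$ has interior points. Using the smallest point of $D$, we see in the same way that the $y$-coordinates are active. Now (2) and (3) follow from Theorem \ref{thm-sing}, as the origin has type $(p,q)$.
\end{proof}

\subsection{Simons cones, the lattice $E_8$ and the Leech lattice}

For $p=q$ the box is a cube, and we can list all singular points. Let
\[L_n=2\Z^n\cup(2\Z^n+\one)\]
be the lattice of integer vectors whose entries all have the same parity.

\begin{theorem}\label{thm-simons}
For every $m\geq2$ there is a connected minimal hypersurface $M\subset\R^{2m}$ with the following properties.
\begin{enumerate}
\item $M$ is invariant under the translations by $L_{2m}$ and under all permutations and sign changes of the coordinates.
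\item $\sing M$ is the set of points of $\Z^{2m}$ with exactly $m$ odd coordinates.
\item At each $P\in\sing M$ the unique tangent cone is
\[\sum_{P_k\ \mathrm{even}}X_k^2=\sum_{P_k\ \mathrm{odd}}X_k^2,\]
with multiplicity one.
\item Up to scaling, $M$ is periodic under $E_8$ if $m=4$, and under the Leech lattice if $m=12$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the proof of Theorem \ref{thm-main} take $p=q=m$ and the solutions of Theorem \ref{thm-AC} (2). After a translation and a scaling, $D=[0,1]^{2m}$. The symmetries of the zero sets give (1).

By the permutation symmetry, $M$ contains all vertices of $D$ with exactly $m$ coordinates equal to $1$. Every other vertex is $\leq$ or $\geq$ one of these. By Corollary \ref{cor-anti} it does not lie on $M$. So (2) and (3) follow from Theorem \ref{thm-sing}.

In the standard coordinates of \cite[Chapter 4]{CS}, the lattice $2E_8$ and the Leech lattice multiplied by $\sqrt8$ consist of integer vectors whose entries all have the same parity. This gives (4).
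\end{proof}

\begin{remark}\
\begin{enumerate}
\item The lattice $L_4$ is similar to $D_4$. After scaling the frame coordinates of \cite{Tk}, Tkachev's hypersurface has the properties (1)--(3) with $m=2$. In this sense the cases $m=4$ and $m=12$ are its analogues in $\R^8$ and $\R^{24}$. For $m=4$, the quotient $M/2E_8$ has exactly $70$ singular points, all modelled on the Simons cone.
\item The lattices in (4) are proper sublattices of $L_{2m}$; the index is two for $E_8$. We do not claim that our examples are zero sets of theta series, as Tkachev's is. Cubic cones, which are also mentioned in \cite[Question 9.5]{Tk}, cannot be obtained by our construction, by Theorem \ref{thm-sing}.
\item For $p\neq q$ the proof does not determine the ratio $a/b$, nor which of the remaining vertices lie on $M$.
\end{enumerate}
\end{remark}

\section{On isoperimetric regions in rectangular tori}

The results of Section 3 also apply to the periodic isoperimetric problem. Let $D$ be a compact box, and let $\Lambda\subset W$ be the lattice of translations. Steiner symmetrization in the $n$ circle factors of $\R^n/\Lambda$ shows that for every volume there is an isoperimetric region $E$ which is $W$-invariant, and whose characteristic function is non-decreasing in each variable on $D$ (see \cite{Ros}). We call such a region {\em symmetrized}, and denote the lift of its boundary to $\R^n$ by $M$.

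We recall the general regularity theory \cite{GMT,Mo}. The regular part of $M$ has constant mean curvature, and $\sing M$ has dimension at most $n-8$. Every tangent cone is the boundary of a perimeter minimizing cone, with the same bound on its singular set. The rescalings converge smoothly and with multiplicity one near its regular points. A point of $M$ is regular if one of its tangent cones is a hyperplane. For symmetrized regions one can say considerably more.

\begin{theorem}
Let $M$ be the boundary of a symmetrized isoperimetric region, and let $l$ be the number of inactive coordinates. Then $\sing M\cap D$ is a union of parallel $l$-dimensional faces of $D$. At each singular point the tangent cone is unique and of the form $C_{p,q}\times\R^l$. In particular, if the region does not split off a circle factor, its boundary has only finitely many singular points in the torus, in every dimension.
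\end{theorem}

\begin{proof}
Conditions (a) and (b) of Definition \ref{def-mon} hold for $M$ and pass to its tangent cones. Condition (c) holds for all of them, because the boundary of a reflection invariant set cannot coincide with the mirror near a regular point. So $M$ is monotone, and its tangent cones at $P\in D$ are monotone with respect to the tangent box at $P$.

Let $P$ be singular. No tangent cone at $P$ is a hyperplane. By Proposition \ref{prop-cone} there are only finitely many possibilities, so the tangent cone $C$ is unique. The inactive coordinates of $M$ are inactive for $C$. If $X_k$ is active for $M$, then $\nu_k$ is a bounded positive Jacobi field on $\reg M\cap S_k$. Lemma \ref{lem-jacobi}, with $z=\pm(X_k-P_k)$, shows that $X_k$ is active for $C$. By Proposition \ref{prop-cone} (2), $P_k$ is then an endpoint of $I_k$, and $C=C_{p,q}\times\R^l$. Since $M$ is translation invariant in the inactive directions, the statement on $\sing M$ follows.
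\end{proof}

\end{document}
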